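\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cgen}[1]{\overline{\langle #1\rangle}}
\newcommand{\from}{\colon}

\DeclareMathOperator{\img}{Im}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Rigidity of Schützenberger groups of primitive substitutions}
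\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A primitive substitution acts on its Schützenberger group by an automorphism. We prove that, for atoroidal substitutions, the group and this automorphism form a complete invariant of the shift space up to flow equivalence and reversal. The proof goes through a profinite rigidity theorem for mapping tori of substitutions. Its main ingredient is a local-to-global principle for conjugacy in profinite completions of cubulated hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Almeida \cite{Almeida2007} attached to every minimal shift space a maximal subgroup of a free profinite monoid, now called its \emph{Schützenberger group}. This profinite group is invariant under conjugacy \cite{Costa2006} and under flow equivalence \cite{Costa2021}. Almeida and Costa \cite{Almeida2013} found a presentation of the group $G(\varphi)$ of a primitive substitution $\varphi$. Goulet-Ouellet used it to give a freeness test, to show that an invertible substitution may have a non-free group \cite{Goulet2022a}, and to determine the pronilpotent quotients \cite{Goulet2022b}. The theory has since been extended to S-adic shift spaces \cite{ACG1,ACG2}.

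These works pass from the shift space to the group. We ask whether one can go back. The group alone is not enough, since it is free of rank $n$ for every dendric shift space on $n$ letters \cite[Theorem~6.5]{Almeida2016}. However, every return substitution of $\varphi$ acts on $G(\varphi)$ by an automorphism, much as the Frobenius acts on the fundamental group of a curve over a finite field. We show that this action supplies the missing information.

Let $\varphi$ and $\psi$ be primitive aperiodic substitutions. Assume that a return substitution of $\psi$ is \emph{atoroidal}, meaning that none of its positive powers fixes a non-trivial conjugacy class of the free group. Our main result, Theorem~\ref{t:main}, states that \emph{the shift space of $\varphi$ is flow equivalent to that of $\psi$, or to its reversal, if and only if some isomorphism $G(\varphi)\to G(\psi)$ carries a positive power of the first automorphism to a positive power of the second, modulo inner automorphisms.} The substitutions need not be invertible. The hypothesis holds for the Tribonacci substitution and for almost all proper substitutions of large constant length, in the sense of Example~\ref{e:generic}. It fails for the Fibonacci and Thue--Morse substitutions, and we do not know whether it can be removed.

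The closest earlier results concern profinite completions of mapping tori. Liu \cite{Liu2023} proved that finite quotients determine a finite-volume hyperbolic 3-manifold up to finitely many possibilities; see \cite[Section~2.3]{Ueki2026} for later developments, including a theorem of Xu. Hughes and Kudlinska \cite{Hughes2023} obtained a similar finiteness result for irreducible free-by-cyclic groups with first Betti number one. Automorphisms of the free group of rank two were treated in \cite{Bridson2017}. We borrow from Liu the idea of matching periodic orbits by means of twisted Lefschetz numbers, and from Wilton and Zalesskii \cite{Wilton2017} the idea of letting the completion of a cubulated group act on a profinite tree. Matching orbits shows that many elements of one group are conjugate into the other, each by its own profinite element. Our main task is to show that a single conjugator works for all of them. This leaves no finite ambiguity.

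Section~\ref{s:preliminaries} fixes notation. Section~\ref{s:tori} introduces the mapping torus of a substitution and proves that the automorphism is a flow invariant. The local-to-global principle is proved for free groups in Section~\ref{s:free} and for cubulated hyperbolic groups in Section~\ref{s:hyperbolic}. In Section~\ref{s:rigidity} we deduce profinite rigidity for the mapping tori, and in Section~\ref{s:flow} we recover the shift space.

\section{Preliminaries}
\label{s:preliminaries}

We mostly follow the notation of \cite{Goulet2022a}. The free group on a finite alphabet $A$ is $F(A)$. The profinite completion of a group $\Gamma$ is $\wh\Gamma$, and a bar denotes closure. Homomorphisms between profinite groups are continuous. The word \emph{generated} has its abstract meaning unless we say otherwise.

A primitive substitution $\varphi$ has a language $L(\varphi)$ and a minimal two-sided shift space $X(\varphi)$, with shift map $S$. It is \emph{aperiodic} if $X(\varphi)$ is infinite. In that case Mossé's recognizability theorem \cite{Mosse1996,Berthe2019} implies that two points $x,x'\in X(\varphi)$ lie in the same orbit whenever $\varphi^n(x)$ and $\varphi^n(x')$ do.

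The \emph{suspension} of a shift space $X$ is the quotient of $X\times\mathbb{R}$ by the relation $(x,u+1)\sim(Sx,u)$. Two shift spaces are \emph{flow equivalent} if a homeomorphism between their suspensions maps flow lines to flow lines and preserves their direction. The \emph{reversal} of $X$ consists of its points read backwards.

A substitution $\sigma$ is \emph{proper} if there are letters $a_1,a_2$ and $n\geq1$ such that $\sigma^n(a)$ begins with $a_1$ and ends with $a_2$ for every letter $a$. Then $\sigma(a_1)$ begins with $a_1$ and $\sigma(a_2)$ ends with $a_2$. By a \emph{proper form} of a primitive aperiodic substitution $\varphi$ we mean one of its return substitutions \cite[Section~2]{Goulet2022a}, or $\varphi$ itself if it is proper. Proper forms exist, and they are proper, primitive and aperiodic. The shift space of a return substitution is conjugate to the system induced by $X(\varphi)$ on a cylinder, so it is flow equivalent to $X(\varphi)$ \cite{Durand1999}.

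\emph{From now on, $\sigma$ and $\tau$ are proper primitive aperiodic substitutions, on alphabets $A$ and $B$ respectively.} Let $\wh\sigma$ be the extension of $\sigma$ to $\wh{F(A)}$, and let $\wh\sigma^\omega=\lim\wh\sigma^{n!}$ be its idempotent power. We put $G_\sigma=\img(\wh\sigma^\omega)$.

\begin{theorem}[{\cite[Theorems~6.2 and~6.4]{Almeida2013}, \cite[Lemma~3.2]{Goulet2022a}}]
If $\sigma$ is a proper form of $\varphi$, then $G(\varphi)\cong G_\sigma$.
\end{theorem}

The restriction $\alpha_\sigma$ of $\wh\sigma$ to $G_\sigma$ is an automorphism, because its idempotent power is the identity. Replacing $\sigma$ by $\sigma^k$ leaves $X(\sigma)$ and $G_\sigma$ unchanged and replaces $\alpha_\sigma$ by $\alpha_\sigma^k$.

\begin{definition}
Let $\alpha$ and $\beta$ be automorphisms of profinite groups $G$ and $H$. The pairs $(G,\alpha)$ and $(H,\beta)$ are \emph{outer conjugate} if $\theta\alpha\theta^{-1}\beta^{-1}$ is inner for some isomorphism $\theta\from G\to H$. They are \emph{commensurable} if $(G,\alpha^k)$ and $(H,\beta^l)$ are outer conjugate for some $k,l\geq1$.
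\end{definition}

Groups act on trees without inversions; see \cite{Serre1980,Culler1987} for background. An automorphism $g$ of a tree either fixes a vertex, or is \emph{loxodromic} and translates a line, its \emph{axis}. Its \emph{characteristic subtree} is its fixed set or its axis, and $\|g\|$ is its translation length. We use three standard facts.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If the characteristic subtrees of $g$ and $h$ are at distance $d>0$, then $\|gh\|=\|g\|+\|h\|+2d$.
\item\label{T2} Finitely many pairwise intersecting subtrees have a common vertex.
\item\label{T3} Let $g,h$ be loxodromic, with axes whose intersection is bounded. For large $n$, the element $g^nh^n$ is loxodromic, and its axis overlaps each of the two axes in a segment whose length tends to infinity with $n$.
\end{enumerate}
For \ref{T3}, fix a vertex $v$. The path from $h^{-n}v$ through $v$ to $g^nv$ follows the two axes, and its translates under $g^nh^n$ fit together with bounded backtracking.

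Finally, by Hall's theorem \cite{Hall1949}, a finitely generated subgroup $H$ of a free group $F$ of finite rank satisfies $\ol H\cap F=H$ and $\ol H\cong\wh H$.

\section{Mapping tori of substitutions}
\label{s:tori}

In this section, we express the pair $(G_\sigma,\alpha_\sigma)$ through a finitely presented group. The \emph{mapping torus} of $\sigma$ is
\begin{equation*}
\Gamma_\sigma=\langle A,t\mid t^{-1}at=\sigma(a)\ (a\in A)\rangle .
\end{equation*}
The \emph{degree} is the homomorphism $\Gamma_\sigma\to\zz$ which kills $A$ and sends $t$ to $1$. It extends to a homomorphism $\wh\Gamma_\sigma\to\wh\zz$.

Let $\iota\from F(A)\to\Gamma_\sigma$ be the natural map. Free groups of finite rank are Hopfian, so the kernels of the powers of $\sigma$ stabilize, and $\ker\iota=\ker\sigma^n$ for large $n$. Hence $\Gamma_\sigma$ is the ascending HNN extension of an injective endomorphism of the non-trivial free group $\iota(F(A))\cong\sigma^n(F(A))$. In particular, it is torsion-free and not cyclic, and the kernel of the degree is the increasing union of the subgroups $t^j\iota(F(A))t^{-j}$. Borisov and Sapir \cite{Borisov2005} proved that such extensions are residually finite, so we regard $\Gamma_\sigma$ as a subgroup of $\wh\Gamma_\sigma$.

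\begin{lemma}\label{l:completion}
We have $\wh\Gamma_\sigma=G_\sigma\rtimes\wh\zz$, where $\iota(x)=\wh\sigma^\omega(x)$ for $x\in F(A)$ and $t^{-1}gt=\alpha_\sigma(g)$ for $g\in G_\sigma$. The pairs $(G_\sigma,\alpha_\sigma)$ and $(G_\tau,\alpha_\tau)$ are outer conjugate if and only if there is a degree-preserving isomorphism $\wh\Gamma_\sigma\to\wh\Gamma_\tau$.
\end{lemma}

\begin{proof}
The formulas define a homomorphism $\Gamma_\sigma\to G_\sigma\rtimes\wh\zz$ with dense image. Let $f$ be a homomorphism from $\Gamma_\sigma$ to a finite group, and let $f_0$ be the continuous extension of $f\iota$ to $\wh{F(A)}$. Since $f_0\wh\sigma$ is $f_0$ followed by conjugation by $f(t)$, we have $f_0\wh\sigma^\omega=f_0$. Thus $gt^\lambda\mapsto f_0(g)f(t)^\lambda$ extends $f$ to $G_\sigma\rtimes\wh\zz$. This proves the first assertion.

A degree-preserving isomorphism restricts to an outer conjugacy between the kernels of the degree. Conversely, if $\theta\alpha_\sigma\theta^{-1}(g)=w^{-1}\alpha_\tau(g)w$ for all $g$, then $\theta$ extends to the semidirect products by $t\mapsto tw$.
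\end{proof}

\begin{definition}
The substitution $\sigma$ is \emph{atoroidal} if there are no $k\geq1$ and $w\in F(A)\setminus\{1\}$ such that $\sigma^k(w)$ is conjugate to $w$.
\end{definition}

The following observation will be used twice. Let $w\in F(A)$ and $j\geq0$. Free reduction in a product of reduced words leaves a factor of each of them. Therefore
\begin{equation}\label{eq:pieces}
\parbox{0.82\linewidth}{every cyclically reduced conjugate of $\sigma^j(w)$ is a concatenation of at most $|w|+1$ words of $L(\sigma)\cup L(\sigma)^{-1}$.}
\end{equation}

\begin{proposition}\label{p:atoroidal}
If $\sigma$ is not atoroidal, then $\Gamma_\sigma$ contains $\zz^2$. If $\sigma$ is atoroidal, then $\Gamma_\sigma$ is hyperbolic and acts freely and cocompactly on a CAT(0) cube complex.
\end{proposition}

\begin{proof}
Suppose that $\sigma^k(w)=uwu^{-1}$ with $w\neq1$. No power of $\sigma$ kills $w$, so $\iota(w)$ and $t^k\iota(u)$ generate a copy of $\zz^2$.

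Now let $\sigma$ be atoroidal. By Mutanguha's theorem \cite{Mutanguha2021}, the ascending HNN extension of an injective endomorphism $\phi$ of a free group of finite rank is hyperbolic unless $\phi^k(w)$ is conjugate to $w^d$ for some $w\neq1$ and $k,d\geq1$. We apply this to the restriction of $\sigma$ to $\sigma^n(F(A))$. The case $d=1$ is excluded by hypothesis. If $d\geq2$, then $\sigma^{kj}(w)$ is conjugate to $w^{d^j}$ for all $j$. By \eqref{eq:pieces}, the language $L(\sigma)$ then contains all powers of a non-empty word, which is impossible in an infinite minimal shift space. Hence $\Gamma_\sigma$ is hyperbolic.

A primitive substitution defines an expanding irreducible train track map of a bouquet of circles. Dowdall, Kapovich and Leininger \cite{Dowdall2017} showed that the injective endomorphism induced by such a map on its stable quotient, here $\iota(F(A))$, is also represented by an expanding irreducible train track map. Hagen and Wise \cite{Hagen2016} showed that the mapping torus group of such a representative, if hyperbolic, acts freely and cocompactly on a CAT(0) cube complex.
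\end{proof}

\begin{example}\label{e:generic}
Consider a proper primitive substitution $\varphi$ such that images of distinct letters have common prefixes and suffixes of length at most $m$, while all images have length at least $2m+2$. It at least doubles the cyclically reduced length of every element, so it has no periodic non-trivial conjugacy class. Suppose also that $ca,cb\in L(\varphi)$ for letters $a,b,c$ with $a\neq b$. The images of the letters under $\varphi^j$ form a prefix code, so $\varphi^j(c)$ extends to a right special factor for every $j$. Hence $\varphi$ is aperiodic and atoroidal. An instance is $0\mapsto0011$, $1\mapsto0101$.

On a fixed alphabet with at least two letters, put $\varphi(a)=a_1w_aa_2$, where the $w_a$ are independent uniformly random words of length $n$. All the above conditions hold, with $m=\lfloor n/3\rfloor$, with probability tending to one.
\end{example}

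\begin{example}
The Tribonacci substitution $0\mapsto01$, $1\mapsto02$, $2\mapsto0$ is invertible and dendric. Its return sets are bases of the free group \cite{Berthe2015}, so its return substitutions are its powers written in other bases. No root of its characteristic polynomial $x^3-x^2-x-1$ is a root of unity. Hence every positive power has an irreducible characteristic polynomial and is an irreducible automorphism.

By \cite[Theorem~4.1]{Bestvina1992}, a power fixing a non-trivial conjugacy class would come from a homeomorphism of a surface with one boundary component. In rank three this surface is non-orientable. Its boundary is then non-zero in homology and gives an eigenvalue $\pm1$, a contradiction. Thus the return substitutions are atoroidal.
\end{example}

We close this section with the easier direction of the main theorem. It requires no assumption on periodic conjugacy classes.

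\begin{proposition}\label{p:invariance}
If $X(\sigma)$ and $X(\tau)$ have homeomorphic suspensions, then $(G_\sigma,\alpha_\sigma)$ and $(G_\tau,\alpha_\tau)$ are commensurable.
\end{proposition}

\begin{proof}
Let $f\from R\to R$ and $g\from R'\to R'$ be the maps of bouquets defined by $\sigma$ and $\tau$. Let $\Omega,\Omega'$ be their inverse limits, $\tilde f,\tilde g$ the induced homeomorphisms, and $\pi,\pi'$ the projections to the initial coordinate. Since the substitutions are proper, $\Omega$ and $\Omega'$ are their tiling spaces, which are homeomorphic to the suspensions, and $\tilde f,\tilde g$ are the inflation maps \cite{Barge2001}. Barge and Swanson \cite{Barge2007} proved that homeomorphic tiling spaces of primitive aperiodic substitutions have inflation maps with topologically conjugate positive powers. After passing to powers, we thus have a homeomorphism $h\from\Omega\to\Omega'$ with $h\tilde f=\tilde gh$.

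Every map from $\Omega$ to a finite graph is homotopic to one of the form $u\pi\tilde f^{-i}$, and $u\pi\simeq u'\pi$ implies $uf^j\simeq u'f^j$ for large $j$ \cite[Chapter~I, \S5]{Mardesic1982}. The same holds for $\Omega'$. Choose $i$ and maps $r,s$ with $\pi'h\tilde f^i\simeq r\pi$ and $\pi h^{-1}\tilde g^i\simeq s\pi'$. Then $rf\pi\simeq gr\pi$ and $sr\pi\simeq f^{2i}\pi$, and symmetrically. Replacing $(i,r,s)$ by $(i+j,rf^j,sg^j)$ for large $j$, we obtain
\begin{equation*}
rf\simeq gr,\qquad sg\simeq fs,\qquad sr\simeq f^{2i},\qquad rs\simeq g^{2i}.
\end{equation*}

On fundamental groups, these are equalities modulo inner automorphisms. Write $r_*\sigma(x)=w^{-1}\tau r_*(x)w$. The assignments $a\mapsto\iota r_*(a)$ and $t\mapsto t\iota(w)$ define a degree-preserving homomorphism $\Gamma_\sigma\to\Gamma_\tau$. It induces $\theta\from G_\sigma\to G_\tau$, which intertwines $\alpha_\sigma$ and $\alpha_\tau$ modulo an inner automorphism. Likewise $s$ induces $\theta'\from G_\tau\to G_\sigma$. By density of the images of $\iota$, the composites $\theta'\theta$ and $\theta\theta'$ equal $\alpha_\sigma^{2i}$ and $\alpha_\tau^{2i}$ modulo inner automorphisms. So $\theta$ is an isomorphism.
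\end{proof}

\section{Integral semigroups in free profinite groups}
\label{s:free}

Let $\Gamma$ be a finitely generated residually finite group. We call an element of $\wh\Gamma$ \emph{integral} if it is conjugate to an element of $\Gamma$. Equivalently, it fixes a point of the coset space $\wh\Gamma/\Gamma$. The goal of this section is the following local-to-global principle.

\begin{theorem}\label{t:free}
Let $F$ be a free group of finite rank, and let $P$ be a non-commutative subsemigroup of $\wh F$ whose elements are all integral. Then $P$ fixes exactly one point of $\wh F/F$.
\end{theorem}

We begin with a construction that is also needed in the next section. Let a finitely generated group $\Gamma$ act cocompactly on a tree $T$. Put
\begin{equation*}
\wh T=\varprojlim U\backslash T,
\end{equation*}
where $U$ ranges over the normal subgroups of finite index. This is a compact graph on which $\wh\Gamma$ acts. The stabilizer of the image of an edge $e$ of $T$ is the closure of $\Gamma_e$. Paths in $\wh T$ are finite, and \emph{components} and distances refer to $\wh T$ as an abstract graph. By compactness, two vertices are at distance at most $n$ if and only if this is true in every $U\backslash T$.

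Let $U^\circ$ be the subgroup generated by the vertex stabilizers in $U$. It is normal in $\Gamma$. By Bass--Serre theory \cite{Serre1980}, the graph $T_U=U^\circ\backslash T$ is a tree, and $F_U=U/U^\circ$ acts freely on it with quotient $U\backslash T$.

\begin{lemma}\label{l:forest}
Every component of $\wh T$ is a tree.
\end{lemma}

\begin{proof}
A cycle in $\wh T$ embeds in some $U\backslash T$. Since $F_U$ is residually finite, this cycle has no closed lift to some finite regular cover of $U\backslash T$. That cover is $U'\backslash T$ for a subgroup $U'$ of finite index. But $\wh T\to U\backslash T$ factors through $U'\backslash T$, a contradiction.
\end{proof}

For the rest of the section, $F$ acts freely and cocompactly on a tree $T$. Then $\wh F$ acts freely on $\wh T$. The components of $\wh T$ are the translates $gT$, and they correspond equivariantly to the cosets $gF$. So an element is integral exactly when it preserves a component.

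For a prime $p$, a \emph{chain} is an element of the inverse limit of the groups of 1-chains of the graphs $U\backslash T$ over $\ff_p$. It may be viewed as a finitely additive measure on the clopen sets of edges of $\wh T$, so it has a closed support. For vertices $u,v$ there is a unique chain $[u,v]$ with boundary $v-u$. Existence follows from compactness. Uniqueness holds because $\varprojlim H_1(U\backslash T;\ff_p)=0$, the map from the level $U^p[U,U]$ to the level $U$ being zero. Consequently $[u,v]$ depends continuously on $u$ and $v$, and $[u,v]+[v,w]=[u,w]$. Its support is finite if and only if $u$ and $v$ lie in the same component.

For a closed subgroup $L$, the map $\wh T\to L\backslash\wh T$ is a covering of abstract graphs. We say that a closed path in $L\backslash\wh T$ \emph{represents} $g\in L$ if one of its lifts goes from a vertex $v$ to $gv$. We write $b_1$ for the first Betti number of a finite graph.

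\begin{lemma}\label{l:betti}
Let $L\leq\wh F$ be topologically generated by $d$ elements, and let $Z$ be a finite subgraph of $L\backslash\wh T$.
\begin{enumerate}
\item For every prime $p$, there is a finite graph $D\supseteq Z$ and a continuous homomorphism $\eta\from L\to H_1(D;\ff_p)$ such that every closed path of $Z$ representing $g$ has class $\eta(g)$. In particular, $b_1(Z)\leq d$.
\item Suppose that $Z$ is connected and $b_1(Z)=d$. View $\pi_1(Z)$ as a subgroup of $L$ by choosing a lift of the base point. Then $\pi_1(Z)$ is dense in $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an open subgroup $K\supseteq L$ such that $Z$ embeds in $D=K\backslash\wh T$. For $g\in L$, let $\eta(g)$ be the image of $[v,gv]$ in $D$. As $g$ acts trivially on $D$, this is a cycle which does not depend on $v$, and $\eta$ is a continuous homomorphism. The subspace $H_1(Z;\ff_p)$ lies in $\eta(L)$, whose dimension is at most $d$. This proves (1).

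The group $K$ is the profinite completion of $\pi_1(D)$, of which $\pi_1(Z)$ is a free factor. Hence $\ol{\pi_1(Z)}$ is free profinite of rank $d$. It is a retract of $K$, and so of $L$. Since $L$ has $d$ topological generators and finitely generated profinite groups are Hopfian, the retraction is injective on $L$. This proves (2).
\end{proof}

\begin{lemma}\label{l:axis}
Let $a\neq1$ be integral. The axes of $a$ in the components that it preserves form a single orbit under $\cgen a$.
\end{lemma}

\begin{proof}
The union of two such axes projects to a finite subgraph of $\cgen a\backslash\wh T$ in which every vertex has degree at least two. Its first Betti number is at most one, so it is a circle. Both axes are components of the preimage of this circle, and $\cgen a$ permutes these components transitively.
\end{proof}

Let $\Ax(a)$ be the union of these axes. It is the orbit of a finite segment under $\cgen a$, so it is compact. A component meets $\Ax(a)$ if and only if $a$ preserves it. The image of $\Ax(a)$ in every $U\backslash T$ is connected, so $[u,v]$ is supported in $\Ax(a)$ whenever $u,v\in\Ax(a)$.

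The next proposition is the central step. A \emph{barbell} is a graph consisting of two disjoint circles and an arc joining them, called the \emph{bridge}.

\begin{proposition}\label{p:pair}
Let $a,b\in\wh F$ be integral, and suppose that $a^nb^n$ is integral for all $n\geq1$. Then $a$ and $b$ preserve a common component of $\wh T$.
\end{proposition}

\begin{proof}
We may assume that $a,b\neq1$. Put $L_n=\cgen{a^n,b^n}$. The union of two distinct barbells has first Betti number at least three, so $L_1\backslash\wh T$ contains at most one barbell. Let $M$ be its number of edges, or zero if there is none. We claim that for every $n$ there is $h\in L_n$ such that a path of length at most $M$ joins $\Ax(a)$ to $h\Ax(b)$.

Let $Z_a$ and $Z_b$ be the images of $\Ax(a)$ and $\Ax(b)$ in $L_n\backslash\wh T$. These finite graphs are traced by cyclically reduced closed paths representing $a^n$ and $b^n$. If they meet, the claim holds. Suppose that they are disjoint. By Lemma~\ref{l:betti}, both are circles. Since $a^nb^n$ is integral, some closed path $\gamma$ represents it.

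Apply Lemma~\ref{l:betti}(1) to the union of $Z_a$, $Z_b$ and $\gamma$. For every prime $p$, the space $\eta(L_n)$ has dimension two, so $\eta(a^n)$ and $\eta(b^n)$ are non-zero. Thus the paths representing $a^n$ and $b^n$ wind exactly once around their circles. The class of $\gamma$ is $\eta(a^n)+\eta(b^n)$, so $\gamma$ meets both circles. A shortest path between the circles therefore completes them to a barbell $Z$.

Lift the bridge of $Z$ to a path which starts in $\Ax(a)$. It ends in $h\Ax(b)$ for some $h\in L_n$. Let $C$ be the component containing this path, and put $b'=hbh^{-1}$. Both $a$ and $b'$ preserve $C$, and their axes in $C$ are disjoint and joined by the lifted bridge. Moreover, $\pi_1(Z)=\langle a^n,b'^n\rangle$. By Lemma~\ref{l:betti}(2),
\begin{equation*}
h\in L_n=\cgen{a^n,b'^n}\subseteq\cgen{a,b'},\qquad\text{whence}\qquad\cgen{a,b'}=L_1 .
\end{equation*}
Hall's theorem, applied in the stabilizer of $C$, now shows that $\langle a,b'\rangle\backslash C$ embeds in $L_1\backslash\wh T$. The core of $\langle a,b'\rangle\backslash C$ is a barbell whose bridge has the same length as that of $Z$. This length is therefore at most $M$, which proves the claim.

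Every open normal subgroup of $\wh F$ contains $L_{j!}$ for large $j$. So the elements $h$ given by the claim tend to $1$ along $n=j!$. By compactness, a path of length at most $M$ joins $\Ax(a)$ to $\Ax(b)$. Its component is preserved by $a$ and $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
Let $a,b\in P$ be elements which do not commute. By Proposition~\ref{p:pair}, they lie in a common conjugate of $F$. By Hall's theorem, they form a basis of the free profinite group $\cgen{a,b}$, so $\cgen a\cap\cgen b=1$. The sets $\Ax(a)$ and $\Ax(b)$ are finite unions of orbits of these two groups, and the action is free. Hence $\Ax(a)\cap\Ax(b)$ is finite.

Let $c\in P$ be any element which does not commute with $a$. Let $C_1$, $C_2$, $C_3$ be components preserved by $\{a,b\}$, $\{b,c\}$, $\{c,a\}$ respectively. Choose vertices $u\in C_1\cap\Ax(a)$ and $v\in C_3\cap\Ax(a)$. The chain $[u,v]$ is supported in $\Ax(a)$. It is also a sum of five chains: a path in $C_1$, a chain in $\Ax(b)$, a path in $C_2$, a chain in $\Ax(c)$ and a path in $C_3$. Its support is therefore finite, so $C_1=C_3$.

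Taking $c=b$ shows that $a$ and $b$ preserve only one component $C$. In general, the argument shows that $C$ is preserved by every $c\in P$ which does not commute with $a$, and by symmetry by every $c\in P$ which does not commute with $b$. Finally, suppose that $c\in P\setminus\{1\}$ commutes with both. Commuting elements of a free group generate a cyclic group, so by Proposition~\ref{p:pair} the element $c$ has a non-trivial power in common with $a$, and one in common with $b$. This contradicts $\cgen a\cap\cgen b=1$.
\end{proof}

\section{Integral semigroups in completions of hyperbolic groups}
\label{s:hyperbolic}

We now extend Theorem~\ref{t:free} to a class of groups which includes the mapping tori of atoroidal substitutions.

\begin{theorem}\label{t:hyperbolic}
Let $\Gamma$ be a non-cyclic hyperbolic group which acts freely and cocompactly on a CAT(0) cube complex. Let $P$ be a subsemigroup of $\wh\Gamma$ whose elements are all integral. Suppose that the subgroup $\Lambda$ generated by $P$ is finitely generated and dense. Then $\Lambda$ fixes exactly one point of $\wh\Gamma/\Gamma$.
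\end{theorem}

We keep this notation throughout the section. The group $\Gamma$ is torsion-free. By Agol's theorem \cite{Agol2013}, it has a normal subgroup of finite index which is the fundamental group of a compact special cube complex. Hyperplanes in such a complex are embedded and two-sided. Quasiconvex subgroups of $\Gamma$ are closed in the profinite topology \cite{Haglund2008}, and so are products of two of them \cite{Minasyan2006}. Quasiconvexity passes to finite intersections and to subgroups of finite index. Finally, a quasiconvex subgroup $H$ has finite height \cite{Gitik1998}: there is $k$ such that no element other than $1$ fixes $k$ distinct points of $\Gamma/H$.

The first lemma lets us pass to subgroups of finite index.

\begin{lemma}\label{l:index}
Let $U$ be a normal subgroup of finite index in $\Gamma$. Then $P\cap\ol U$ consists of integral elements of $\wh U=\ol U$. It generates $\Lambda\cap\ol U$, which is finitely generated and dense in $\ol U$. If $\Lambda\cap\ol U$ fixes exactly one point of $\wh U/U$, then $\Lambda$ fixes exactly one point of $\wh\Gamma/\Gamma$.
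\end{lemma}

\begin{proof}
The natural map $\wh U/U\to\wh\Gamma/\Gamma$ is a bijection, and $\Lambda\cap\ol U$ is normal of finite index in $\Lambda$. This gives everything except generation.

Let $\Lambda'$ be generated by $P\cap\ol U$, and put $n=2[\Gamma:U]$. For $s\in P$ and $x\in P\cap\ol U$, the elements $sxs^{-1}=(sxs^{n-1})s^{-n}$ and $s^{-1}xs=s^{-n}(s^{n-1}xs)$ belong to $\Lambda'$. So $\Lambda'$ is normal in $\Lambda$. The elements of $P$ have finite order modulo $\Lambda'$, so $P$ maps onto $\Lambda/\Lambda'$. Every element of $\Lambda\cap\ol U$ is thus congruent to an element of $P\cap\ol U$, and lies in $\Lambda'$.
\end{proof}

Next we find a tree in which a long segment determines a point of $\wh\Gamma/\Gamma$.

\begin{lemma}\label{l:segments}
After replacing $\Gamma$ by a normal subgroup of finite index, there is a cocompact action of $\Gamma$ on a tree $T$ with the following properties.
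\begin{enumerate}
\item There are two loxodromic elements with distinct axes.
\item The natural map $T\to\wh T$ is injective.
\item There is $k$ such that, for $g,h\in\wh\Gamma$, the trees $gT$ and $hT$ share a segment of length $k$ only if $g\Gamma=h\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\Gamma=\pi_1(Y)$ with $Y$ compact special. The lifts of a hyperplane of $Y$ to the universal cover are disjoint, so they are dual to a tree. The combinatorial distance in the universal cover is the sum of the distances in these finitely many trees. On one of them, say $T$, the orbits of $\Gamma$ are therefore unbounded, and $\Gamma$ has a loxodromic element.

There is one orbit of edges in $T$. Edge stabilizers are hyperplane stabilizers, so they are quasiconvex. Choose $k$ such that no non-trivial element fixes $k$ edges. If $\Gamma$ preserved a line, it would act faithfully on it and would be cyclic. This gives (1). Since edge stabilizers are closed, $T\to\wh T$ is injective on edges, and (2) follows from Lemma~\ref{l:forest}.

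For (3), we first recall why $\ol H\cap\ol K=\ol{H\cap K}$ for quasiconvex subgroups $H$ and $K$; compare \cite{Minasyan2023}. Let $g\in\ol H\cap\ol K$, and let $U$ be normal of finite index. Write $g=hu$ with $h\in H$ and $u\in\ol{H\cap U}$. Then $h$ lies in the closure of $K(H\cap U)$, hence in this product, hence in $(H\cap K)U$. So $g\in(H\cap K)\ol U$ for every $U$, as required.

Now suppose that $g\in\wh\Gamma$ maps distinct edges $e_1,\dots,e_k$ of $T$ into $T$. Let $H_j$ be the subgroup of $\Gamma$ fixing $e_1,\dots,e_j$, with $H_0=\Gamma$. We show by induction that $g\in\Gamma\,\ol{H_j}$. For the inductive step, assume that $g\in\ol{H_j}$, put $e=e_{j+1}$, and write $ge=ye$ with $y\in\Gamma$. Then $y$ lies in the closure of $H_j\Gamma_e$, hence in this product. So $ge=he$ for some $h\in H_j$, and
\begin{equation*}
h^{-1}g\in\ol{H_j}\cap\ol{\Gamma_e}=\ol{H_{j+1}}.
\end{equation*}
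As $H_k=1$, we conclude that $g\in\Gamma$, which proves (3).
\end{proof}

By Lemma~\ref{l:index}, we may assume that $\Gamma$ itself acts on such a tree. The components of $\wh T$ may now be much larger than the translates of $T$. We study them through the free actions of $F_U$ on $T_U$. The group $\Gamma/U^\circ$ contains $F_U$ with finite index, so both groups define the same completion $\wh T_U$. There are $\wh\Gamma$-equivariant graph morphisms
\begin{equation*}
\wh T\to\wh T_U\to U\backslash T,
\end{equation*}
and $\wh T$ is the inverse limit of the $\wh T_U$. The group $\ol U$ acts on $\wh T_U$ through its quotient $\wh F_U$, which acts freely.

Every finite subgraph of $\wh T$ embeds in $\wh T_U$ for small $U$. In particular, a line translated by an element of $\wh\Gamma$ maps isomorphically to a line of $\wh T_U$ for small $U$, since absence of backtracking can be checked on a finite segment. Two distinct lines of this kind in $T$ remain distinct, as one sees by also embedding a finite subtree containing a place where they separate. By Lemma~\ref{l:segments}(1), there is therefore $U_0$ such that $\Gamma/U^\circ$ is not virtually cyclic for any $U\leq U_0$. We consider only such $U$, for which $F_U$ is non-abelian.

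By Lemma~\ref{l:index}, the image of $P\cap\ol U$ in $\wh F_U$ is a non-commutative semigroup of integral elements. By Theorem~\ref{t:free}, the group $\Lambda\cap\ol U$ preserves a unique component $C_U$ of $\wh T_U$. By normality, $\Lambda$ preserves $C_U$.

Put $\Lambda_0=\Lambda\cap\ol{U_0}$, and fix $a,b\in P\cap\ol{U_0}$ whose images in $\wh F_{U_0}$ do not commute. Note that an element of $\ol{U_0}$ with non-trivial image in $\wh F_{U_0}$ fixes no vertex of $\wh T$ or of any $\wh T_U$.

\begin{lemma}\label{l:component}
The group $\Lambda$ preserves a component $C$ of $\wh T$, and this is the only component preserved by $\Lambda_0$.
\end{lemma}

\begin{proof}
Each $s\in P$ preserves a translate of $T$, so it moves some vertex of $\wh T$ by a finite distance $n(s)$. Hence, for every $U$, it has translation length at most $n(s)$ on some component of $\wh T_U$. It has the same translation length on $C_U$. Indeed, a positive power of $s$ lies in $\ol U$, and either this power acts trivially or Lemma~\ref{l:axis} applies to it.

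Choose generators $s_1,\dots,s_d\in P$ of $\Lambda$, and let $n$ bound all $n(s_i)$ and $n(s_is_j)$. By \ref{T1}, the characteristic subtrees of the $s_i$ in $C_U$ are pairwise at distance at most $n$. By \ref{T2}, some vertex is within $n$ of all of them, and each $s_i$ moves it by at most $3n$. So the vertices of $U\backslash T$ moved by at most $3n$ by every $s_i$ form a non-empty finite set. These sets form an inverse system. A point of the limit is a vertex of $\wh T$ with the same property, and $\Lambda$ preserves its component.

For uniqueness, let $v$ and $v'$ be vertices in components preserved by $\Lambda_0$. Let $m$ bound their displacements under $a$ and $b$. Their images in $\wh T_U$ lie in $C_U$, within distance $m$ of the axes of $a$ and $b$. If these axes shared a segment of length $\|a\|+\|b\|$, then a commutator of $a$ with $b$ or $b^{-1}$ would fix a vertex, contrary to the choice of $a$ and $b$. So their overlap has length at most $2m$, and the images of $v$ and $v'$ are at distance at most $4m$. This holds for all $U$, so $v$ and $v'$ lie in the same component.
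\end{proof}

\begin{lemma}\label{l:lines}
If $s\in P$ is loxodromic on $C$, then its axis is contained in a translate of $T$.
\end{lemma}

\begin{proof}
Let $\ell$ be the axis, and let $gT$ be a translate preserved by $s$. For small $U$, the line $\ell$ maps isomorphically to a line of $\wh T_U$. Thus a power of $s$ has non-trivial image in $\wh F_U$, and $s$ fixes no vertex of $\wh T$. So $s$ has an axis $\ell'$ in $gT$, which also maps isomorphically to a line for small $U$.

Parametrize both lines in the direction of translation, and let $d$ be the translation length on $\ell'$. By Lemma~\ref{l:axis}, there are $h\in\cgen s$ and $j\in\zz$ such that $h\ell'(i+j)$ and $\ell(i)$ have the same image in $\wh T_U$ for all $i$. Multiplying $h$ by a power of $s$, we may require $0\leq j<d$. The pairs $(h,j)$ with these properties form a non-empty compact set which decreases with $U$. A pair common to all these sets gives $\ell=h\ell'\subseteq hgT$.
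\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hyperbolic}]
Let $s\in P$ be loxodromic on $C$. By Lemmas~\ref{l:segments}(3) and~\ref{l:lines}, there is a unique coset $c(s)=g\Gamma$ such that $gT$ contains the axis of $s$. The tree $sgT$ also contains this axis, so $s$ fixes $c(s)$.

Let $s,s'\in P$ both be loxodromic on $C$. If their axes share a segment of length $k$, then $c(s)=c(s')$. Otherwise, \ref{T3} gives $c(s)=c(s^ns'^n)=c(s')$ for large $n$. So all loxodromic elements of $P$ fix the same coset $c$.

For $s\in P\cap\ol{U_0}$, at least one of $s$ and $sa$ has non-trivial image in $\wh F_{U_0}$ and is therefore loxodromic. Since $a$ is loxodromic too, $s$ fixes $c$. By Lemma~\ref{l:index}, the group $\Lambda_0$ fixes $c$.

If $\Lambda_0$ fixes a coset $g\Gamma$, then $gT\subseteq C$ by Lemma~\ref{l:component}. Being a subtree preserved by $a$, the tree $gT$ contains the axis of $a$, so $g\Gamma=c$. Thus $\Lambda_0$ has exactly one fixed point, and Lemma~\ref{l:index} completes the proof.
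\end{proof}

\section{Profinite rigidity of mapping tori}
\label{s:rigidity}

We return to substitutions. The next theorem says that every outer conjugacy between the pairs of $\sigma$ and $\tau$ comes from an isomorphism of discrete groups.

\begin{theorem}\label{t:rigidity}
Suppose that $\tau$ is atoroidal, and let $\Theta\from\wh\Gamma_\sigma\to\wh\Gamma_\tau$ be a degree-preserving isomorphism. Then $\sigma$ is atoroidal, and $\Theta(\Gamma_\sigma)=g\Gamma_\tau g^{-1}$ for some $g\in\wh\Gamma_\tau$.
\end{theorem}

The semigroup needed for Theorem~\ref{t:hyperbolic} comes from the prefix-suffix automaton of \cite{Canterini2001}. The \emph{prefix graph} of $\sigma$ has vertex set $A$. For every factorization $\sigma(a)=pbq$ with $b\in A$, it has an edge from $a$ to $b$ labelled $tp\in\Gamma_\sigma$; we omit $\iota$ from the notation. The label of a path is the product of the labels of its edges. Since $pt=t\sigma(p)$, the paths of length $k$ from $a$ to $b$ correspond to the factorizations $\sigma^k(a)=pbq$, and their labels are $t^kp$. The graph is strongly connected by primitivity.

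Let $a_1,a_2$ be the letters in the definition of properness, and let $P_\sigma$ be the semigroup of labels of non-empty closed paths at $a_1$.

\begin{lemma}\label{l:generation}
The semigroup $P_\sigma$ generates $\Gamma_\sigma$ as a group.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the subgroup it generates. As $\sigma(a_1)$ begins with $a_1$, we have $t\in\Lambda$. By properness, from every vertex there is a path to $a_1$ labelled by a power of $t$. Hence the label of every path starting at $a_1$ lies in $\Lambda$. So do all proper prefixes of the words $\sigma^k(a_1)$. Every letter is the quotient of two consecutive such prefixes.
\end{proof}

The next proposition adapts Liu's use of twisted Lefschetz numbers \cite{Liu2023}. Because substitutions are positive, all closed paths contribute with the same sign.

\begin{proposition}\label{p:traces}
If $\Theta\from\wh\Gamma_\sigma\to\wh\Gamma_\tau$ is a degree-preserving isomorphism, then every element of $\Theta(P_\sigma)$ is integral.
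\end{proposition}

\begin{proof}
Let $V$ be a continuous finite-dimensional representation of $\wh\Gamma_\sigma$ over a finite prime field, with character $\chi$. Write $G=G_\sigma$. The group $\wh\Gamma_\sigma$ acts on the space $\Der(G,V)$ of continuous crossed homomorphisms by $(g\delta)(x)=g\delta(g^{-1}xg)$. There is an equivariant exact sequence
\begin{equation*}
0\to V^G\to V\to\Der(G,V)\to H^1(G,V)\to0,
\end{equation*}
and $G$ acts trivially on $V^G$ and $H^1(G,V)$. Therefore, for $k\geq1$, the quantity
\begin{equation*}
\lambda_k(V)=\tr\bigl(g\mid\Der(G,V)\bigr)-\chi(g)
\end{equation*}
is the same for all $g$ of degree $k$. It is thus preserved by $\Theta$.

We compute it with $g=t^k$. Composition with $\iota$ embeds $\Der(G,V)$ in the space $\Der(F(A),V)\cong V^A$. The action of $t$ is the restriction of the operator $\Phi$ given by
\begin{equation*}
(\Phi\delta)(a)=t\,\delta(\sigma(a))=\sum_{\sigma(a)=pbq}tp\,\delta(b).
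\end{equation*}
Each $\delta\in\Der(F(A),V)$ has a continuous extension $\wh\delta$ to $\wh{F(A)}$. For large $n$, the crossed homomorphism $\Phi^{n!}\delta$ is the restriction of $\wh\delta\,\wh\sigma^\omega$, which comes from $\Der(G,V)$. So $\Phi$ is nilpotent modulo $\Der(G,V)$, and the trace of $\Phi^k$ may be computed on $V^A$. Let $\Pi_k(\sigma)$ be the multiset of labels of all closed paths of length $k$. We obtain
\begin{equation*}
\lambda_k(V)=\sum_{x\in\Pi_k(\sigma)}\chi(x)-\chi(t^k).
\end{equation*}

The prefix graph has a loop at $a_1$ labelled $t$. Writing $\sigma(a_2)=pa_2$, we find a loop at $a_2$ labelled $tp=a_2ta_2^{-1}$. These loops are distinct, because a primitive substitution fixes no letter. So at least two members of $\Pi_k(\sigma)$ are conjugate to $t^k$. Remove one of them and call the resulting multiset $\Pi'_k(\sigma)$. Every member of $\Pi_k(\sigma)$ is conjugate to a member of $\Pi'_k(\sigma)$, and
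\begin{equation}\label{eq:traces}
\sum_{x\in\Pi'_k(\sigma)}\chi(\Theta(x))=\sum_{y\in\Pi'_k(\tau)}\chi(y)
\end{equation}
for every character $\chi$ of $\wh\Gamma_\tau$ over a finite prime field.

Only finitely many elements of $\wh\Gamma_\tau$ occur in \eqref{eq:traces}. Choose a finite quotient $Q$ in which those that are not conjugate remain so. Choose a prime congruent to $1$ modulo $|Q|$ and larger than the sizes of both multisets. Over the corresponding field, the characters of $Q$ span its class functions. Hence every conjugacy class occurs equally often on the two sides of \eqref{eq:traces}. In particular, each $\Theta(x)$ is conjugate to some $y\in\Gamma_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigidity}]
By Propositions~\ref{p:atoroidal} and~\ref{p:traces} and Lemma~\ref{l:generation}, Theorem~\ref{t:hyperbolic} applies to $\Gamma_\tau$ and $\Theta(P_\sigma)$. After composing $\Theta$ with an inner automorphism, we may therefore assume that $\Theta(\Gamma_\sigma)\subseteq\Gamma_\tau$. A hyperbolic group contains no $\zz^2$, so $\sigma$ is atoroidal. The same argument then applies to $\Theta^{-1}$, and gives $h\in\wh\Gamma_\sigma$ with
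\begin{equation*}
\Gamma_\sigma\subseteq\Theta^{-1}(\Gamma_\tau)\subseteq h\Gamma_\sigma h^{-1}.
\end{equation*}
Thus $\Gamma_\sigma$ fixes both the trivial coset and $h\Gamma_\sigma$. Uniqueness in Theorem~\ref{t:hyperbolic}, with $P=\Gamma_\sigma$, gives $h\in\Gamma_\sigma$. Both inclusions are therefore equalities.
\end{proof}

When $\sigma$ is invertible, $G_\sigma$ is the whole free profinite group, and the kernel of the degree in $\Gamma_\sigma$ is $F(A)$. Restricting to these kernels gives the following.

\begin{corollary}
Suppose that $\sigma$ and $\tau$ are invertible substitutions on the same alphabet $A$, and that $\tau$ is atoroidal. If they are conjugate in $\Out(\wh{F(A)})$, then they are conjugate in $\Out(F(A))$.
\end{corollary}

\section{A complete invariant of flow equivalence}
\label{s:flow}

We can now state and prove the main result.

\begin{theorem}\label{t:main}
Let $\varphi$ and $\psi$ be primitive aperiodic substitutions, with proper forms $\sigma$ and $\tau$. Suppose that $\tau$ is atoroidal. The following are equivalent.
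\begin{enumerate}
\item The shift space $X(\varphi)$ is flow equivalent to $X(\psi)$ or to its reversal.
\item The pairs $(G(\varphi),\alpha_\sigma)$ and $(G(\psi),\alpha_\tau)$ are commensurable.
\end{enumerate}
\end{theorem}

A shift space and its reversal have homeomorphic suspensions, so (1) implies (2) by Proposition~\ref{p:invariance}.

Assume (2). After replacing $\sigma$ and $\tau$ by positive powers, Lemma~\ref{l:completion} and Theorem~\ref{t:rigidity} give a degree-preserving isomorphism $\Theta\from\Gamma_\sigma\to\Gamma_\tau$. We turn it into a flow equivalence in four steps.
\begin{enumerate}[label=\emph{Step \arabic*.},align=left]
\item We extract from $\Theta$ a homomorphism $r\from F(A)\to F(B)$.
\item We apply $r$ to points of $X(\sigma)$ and reduce the resulting infinite words.
\item We show that the reduced words lie in $X(\tau)$ or in a copy of its reversal.
\item We construct a homeomorphism of suspensions.
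\end{enumerate}

\subsection*{Step 1}

Choose $n\geq1$ such that the kernels of the two maps $\iota$ are $\ker\sigma^n$ and $\ker\tau^n$. After composing $\Theta$ with $x\mapsto t^{-j}xt^j$ for large $j$, we have $\Theta\iota(F(A))\subseteq\iota(F(B))$ and $\Theta(t)=t\iota(w)$ for some $w\in F(B)$. Choose $r\from F(A)\to F(B)$ with $\iota r=\Theta\iota$. Then $r\sigma(x)$ and $w^{-1}\tau r(x)w$ have the same image under $\iota$. Replace $r$ by $\tau^nr$ and $w$ by $\tau^n(w)$, and conjugate $\Theta$ accordingly. This gives
\begin{equation}\label{eq:intertwine}
r\sigma(x)=w^{-1}\tau r(x)w\qquad(x\in F(A)).
\end{equation}

Similarly, there are $j\geq0$ and $s_0\from F(B)\to F(A)$ with $\iota s_0(x)=t^{-j}\Theta^{-1}(\iota(x))t^j$. Then $\iota s_0r=\iota\sigma^j$. With $s=\sigma^ns_0$ and $N=n+j$, we obtain
\begin{equation}\label{eq:inverse}
sr=\sigma^N .
\end{equation}
Let $K$ bound the lengths of the images of letters under $r$ and $s$. Since $\sigma$ does not shorten positive words, \eqref{eq:inverse} yields
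\begin{equation}\label{eq:lipschitz}
|u|/K\leq|r(u)|\leq K|u|\qquad(u\in A^*).
\end{equation}

\subsection*{Step 2}

For $x\in X(\sigma)$, define vertices $p_i$ of the Cayley tree of $F(B)$ by $p_0=1$ and $p_{i+1}=p_ir(x_i)$, for $i\in\zz$. By \eqref{eq:lipschitz}, these sequences are quasi-geodesics with constants independent of $x$. So there is $D$, independent of $x$, such that the sequence lies at Hausdorff distance at most $D$ from a line $\ell(x)$. We orient the line towards the limit of $p_i$ as $i\to+\infty$.

Let $q_i$ be the projection of $p_i$ to $\ell(x)$. Let $y(x)$ be the bi-infinite reduced word read along $\ell(x)$, with origin at $q_0$. Let $c_i(x)$ be the signed distance from $q_0$ to $q_i$, and put $c=c_1$. Then
\begin{equation*}
y(Sx)=S^{c(x)}y(x),\qquad c_{i+1}(x)=c(x)+c_i(Sx).
\end{equation*}
The segment from $q_{-i}$ to $q_i$ is obtained from the geodesic between $p_{-i}$ and $p_i$ by removing at most $D$ edges at each end. It follows that $y$ and $c$ are continuous.

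Fix an integer $m>K(K+2D)$. We claim that $c_m>0$ everywhere. Consecutive $q_i$ are at distance at most $K$ and tend to the positive end of $\ell(x)$. If $c_m(x)\leq0$, then $q_j$ is within $K$ of $q_0$ for some $j\geq m$. So $p_j$ is within $K+2D$ of $p_0$, contrary to \eqref{eq:lipschitz}.

\subsection*{Step 3}

Let $X(\tau)^{-1}$ consist of the formal inverses of the points of $X(\tau)$. It is the reversal of $X(\tau)$ written in the alphabet $B^{-1}$.

Fix $a\in A$. The word $\sigma^j(a)$ occurs in every $x\in X(\sigma)$. So the reduced word $r\sigma^j(a)$ occurs in $y(x)$, once at most $D$ letters are removed at each end. Applying \eqref{eq:lipschitz} to the powers of $\sigma^j(a)$ shows that the cyclically reduced core of $r\sigma^j(a)$ has length at least $|\sigma^j(a)|/K$. By \eqref{eq:intertwine}, this core is conjugate to $\tau^jr(a)$. By \eqref{eq:pieces}, it is a concatenation of at most $|r(a)|+1$ words of $L(\tau)\cup L(\tau)^{-1}$.

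Hence $y(x)$ contains arbitrarily long words of $L(\tau)$, or arbitrarily long words of $L(\tau)^{-1}$. The middle of each occurrence is within $K$ of some $q_i$. By compactness and continuity, there is $x'\in X(\sigma)$ with $y(x')\in Y$, where $Y$ is either $X(\tau)$ or $X(\tau)^{-1}$. The set $y^{-1}(Y)$ is non-empty, closed and shift invariant. By minimality it is all of $X(\sigma)$.

\subsection*{Step 4}

Put $\bar c=c_m/m$ and $\beta=(c_0+\dots+c_{m-1})/m$. Then $\bar c>0$ and $\bar c=c+\beta\circ S-\beta$. The formula
\begin{equation*}
h(x,u)=\bigl(y(x),\,\beta(x)+u\,\bar c(x)\bigr),\qquad 0\leq u\leq1,
\end{equation*}
therefore defines a continuous map from the suspension of $X(\sigma)$ to that of $Y$. Neither suspension has a closed flow line, so $h$ maps each flow line bijectively onto a flow line and preserves its direction. The image of $h$ is closed and invariant under the flow, so $h$ is onto.

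To prove injectivity, suppose that $y(x)$ and $y(x')$ lie in the same orbit. Then $\ell(x')=g\ell(x)$ for some $g\in F(B)$. The homomorphism $s$ is Lipschitz, so it preserves finiteness of Hausdorff distance. By \eqref{eq:inverse}, it sends the vertices $p_i$ associated with $x$ to a coarsely dense subset of the line labelled $\sigma^N(x)$ in the Cayley tree of $F(A)$. The same holds for $x'$. So the line labelled $\sigma^N(x')$ is at finite Hausdorff distance from the translate by $s(g)$ of the line labelled $\sigma^N(x)$. These two lines must coincide. Both labels are positive, so $\sigma^N(x')$ is a shift of $\sigma^N(x)$. By recognizability, $x$ and $x'$ lie in the same orbit.

Thus $h$ is a continuous bijection of compact Hausdorff spaces, and it is a flow equivalence from $X(\sigma)$ to $Y$. Since $X(\sigma)$ and $X(\tau)$ are flow equivalent to $X(\varphi)$ and $X(\psi)$, Theorem~\ref{t:main} follows.\qed

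\begin{remark}
Proposition~\ref{p:invariance} and Theorem~\ref{t:rigidity} show that being atoroidal is a flow invariant. In particular, the hypothesis of Theorem~\ref{t:main} does not depend on the chosen proper form. It enters the proof only through the cube complex of Proposition~\ref{p:atoroidal}. Neither Proposition~\ref{p:traces} nor Steps~1--4 use it.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Agol2013}
I.~Agol. The virtual Haken conjecture, with an appendix by I.~Agol, D.~Groves and J.~Manning. {\em Doc. Math.}, 18:1045--1087, 2013.

\bibitem{Almeida2007}
J.~Almeida. Profinite groups associated with weakly primitive substitutions. {\em J. Math. Sci.}, 144:3881--3903, 2007.

\bibitem{Almeida2013}
J.~Almeida and A.~Costa. Presentations of Sch\"utzenberger groups of minimal subshifts. {\em Israel J. Math.}, 196:1--31, 2013.

\bibitem{Almeida2016}
J.~Almeida and A.~Costa. A geometric interpretation of the Sch\"utzenberger group of a minimal subshift. {\em Ark. Mat.}, 54:243--275, 2016.

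\bibitem{ACG1}
J.~Almeida, A.~Costa, and H.~Goulet-Ouellet. Profinite approach to S-adic shift spaces I: Saturating directive sequences. arXiv:2509.00991.

\bibitem{ACG2}
J.~Almeida, A.~Costa, and H.~Goulet-Ouellet. Profinite approach to S-adic shift spaces II: Invertible directive sequences. arXiv:2611.04737.

\bibitem{Barge2001}
M.~Barge and B.~Diamond. A complete invariant for the topology of one-dimensional substitution tiling spaces. {\em Ergodic Theory Dynam. Systems}, 21:1333--1358, 2001.

\bibitem{Barge2007}
M.~Barge and R.~Swanson. Rigidity in one-dimensional tiling spaces. {\em Topology Appl.}, 154:3095--3099, 2007.

\bibitem{Berthe2015}
V.~Berth\'e, C.~De Felice, F.~Dolce, J.~Leroy, D.~Perrin, C.~Reutenauer, and G.~Rindone. Acyclic, connected and tree sets. {\em Monatsh. Math.}, 176:521--550, 2015.

\bibitem{Berthe2019}
V.~Berth\'e, W.~Steiner, J.~M. Thuswaldner, and R.~Yassawi. Recognizability for sequences of morphisms. {\em Ergodic Theory Dynam. Systems}, 39:2896--2931, 2019.

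\bibitem{Bestvina1992}
M.~Bestvina and M.~Handel. Train tracks and automorphisms of free groups. {\em Ann. of Math.}, 135:1--51, 1992.

\bibitem{Borisov2005}
A.~Borisov and M.~Sapir. Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms. {\em Invent. Math.}, 160:341--356, 2005.

\bibitem{Bridson2017}
M.~R. Bridson, A.~W. Reid, and H.~Wilton. Profinite rigidity and surface bundles over the circle. {\em Bull. London Math. Soc.}, 49:831--841, 2017.

\bibitem{Canterini2001}
V.~Canterini and A.~Siegel. Automate des pr\'efixes-suffixes associ\'e \`a une substitution primitive. {\em J. Th\'eor. Nombres Bordeaux}, 13:353--369, 2001.

\bibitem{Costa2006}
A.~Costa. Conjugacy invariants of subshifts: An approach from profinite semigroup theory. {\em Int. J. Algebra Comput.}, 16:629--655, 2006.

\bibitem{Costa2021}
A.~Costa and B.~Steinberg. The Karoubi envelope of the mirage of a subshift. {\em Comm. Algebra}, 49:4820--4856, 2021.

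\bibitem{Culler1987}
M.~Culler and J.~W. Morgan. Group actions on $\mathbb{R}$-trees. {\em Proc. London Math. Soc.}, 55:571--604, 1987.

\bibitem{Dowdall2017}
S.~Dowdall, I.~Kapovich, and C.~J. Leininger. Endomorphisms, train track maps, and fully irreducible monodromies. {\em Groups Geom. Dyn.}, 11:1179--1200, 2017.

\bibitem{Durand1999}
F.~Durand, B.~Host, and C.~Skau. Substitutional dynamical systems, Bratteli diagrams and dimension groups. {\em Ergodic Theory Dynam. Systems}, 19:953--993, 1999.

\bibitem{Gitik1998}
R.~Gitik, M.~Mitra, E.~Rips, and M.~Sageev. Widths of subgroups. {\em Trans. Amer. Math. Soc.}, 350:321--329, 1998.

\bibitem{Goulet2022a}
H.~Goulet-Ouellet. Freeness of Sch\"utzenberger groups of primitive substitutions. {\em Int. J. Algebra Comput.}, 32:1101--1123, 2022. arXiv:2109.11957.

\bibitem{Goulet2022b}
H.~Goulet-Ouellet. Pronilpotent quotients associated with primitive substitutions. {\em J. Algebra}, 606:341--370, 2022.

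\bibitem{Hagen2016}
M.~F. Hagen and D.~T. Wise. Cubulating hyperbolic free-by-cyclic groups: The irreducible case. {\em Duke Math. J.}, 165:1753--1813, 2016.

\bibitem{Haglund2008}
F.~Haglund and D.~T. Wise. Special cube complexes. {\em Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem{Hall1949}
M.~Hall. Coset representations in free groups. {\em Trans. Amer. Math. Soc.}, 67:421--432, 1949.

\bibitem{Hughes2023}
S.~Hughes and M.~Kudlinska. On profinite rigidity amongst free-by-cyclic groups I: The generic case. arXiv:2303.16834.

\bibitem{Liu2023}
Y.~Liu. Finite-volume hyperbolic 3-manifolds are almost determined by finite quotient groups. {\em Invent. Math.}, 231:741--804, 2023.

\bibitem{Mardesic1982}
S.~Marde\v{s}i\'c and J.~Segal. {\em Shape Theory}. North-Holland, 1982.

\bibitem{Minasyan2006}
A.~Minasyan. Separable subsets of GFERF negatively curved groups. {\em J. Algebra}, 304:1090--1100, 2006.

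\bibitem{Minasyan2023}
A.~Minasyan. On double coset separability and the Wilson--Zalesskii property. {\em Bull. London Math. Soc.}, 55:1033--1040, 2023.

\bibitem{Mosse1996}
B.~Moss\'e. Reconnaissabilit\'e des substitutions et complexit\'e des suites automatiques. {\em Bull. Soc. Math. France}, 124:329--346, 1996.

\bibitem{Mutanguha2021}
J.~P. Mutanguha. The dynamics and geometry of free group endomorphisms. {\em Adv. Math.}, 384:107714, 2021.

\bibitem{Serre1980}
J.-P. Serre. {\em Trees}. Springer, 1980.

\bibitem{Ueki2026}
J.~Ueki. Effective detection of $F_2$-by-$\mathbb{Z}$ groups by finite groups. arXiv:2612.00365.

\bibitem{Wilton2017}
H.~Wilton and P.~Zalesskii. Distinguishing geometries using finite quotients. {\em Geom. Topol.}, 21:345--384, 2017.

\end{thebibliography}
\end{document}
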